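\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Loc}{\operatorname{Loc}}

\title{Logarithmic corrections in 2D $OSp(1|2s)$ lattice sigma models:\\ a proof without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-dimensional sigma model on the supersphere $S^{0|2s}$ is expected to flow to a theory of free symplectic fermions, up to logarithmic corrections. These corrections have been obtained by formal perturbation theory and from the Bethe ansatz for integrable spin chains.

We prove them for the nearest-neighbour lattice sigma model, for every $s\geq1$ and every small enough coupling. On a cylinder of circumference $L$, the low-lying spectrum of the transfer matrix converges to the free one, and we determine the $1/\log L$ correction to the mean scaled gap at every level and in every charge sector. This gives infinitely many individual gaps, among them the main family computed by Granet, Jacobsen and Saleur for $OSp(1|2)$. In the plane, the two-point function of the $\ell$-th spherical harmonic grows like $(\log|x|)^{\ell(2s+1-\ell)/(2s+1)}$. The proof is a convergent renormalization group that preserves the full symmetry.
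\end{abstract}

\tableofcontents

\section{Introduction}

A continuous symmetry can be broken in two dimensions if the Boltzmann weights are not positive. The standard examples are the sigma models on the superspheres $S^{r-1|2s}$ with $N\equiv r-2s<2$, whose perturbative beta function drives the coupling to zero at large distances \cite{denseloops}. The coupling decreases only like $1/\log L$, so the free Goldstone theory is approached with logarithmic corrections.

Granet, Jacobsen and Saleur \cite{GJS} computed these corrections for $OSp(r|2)$ with $r=1,2,3$. Their most detailed case is $OSp(1|2)$. For a family of states labelled by two integers $m,\bar m\geq0$ they found the scaled gaps
\begin{equation}\label{eq:GJS}
X\simeq\frac{m(m+1)+\bar m(\bar m+1)}{2}-\frac{m\bar m+\frac12(m+\bar m)+1}{3\log L}\,,
\end{equation}
and they deduced that the two-point function of the order parameter grows like $(\log|x|)^{2/3}$. The derivation inserts the one-loop running coupling into first-order perturbation theory, and it is supported by the Bethe equations of one integrable chain. It gives no control of the higher orders. That other lattice models behave in the same way is an assumption of universality.

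The purpose of this paper is to prove these predictions, and their extension to all $OSp(1|2s)$, for the nearest-neighbour lattice sigma model in a whole interval of couplings $0<g\leq g_{\max}$. No integrability is used. We obtain three results.
\begin{itemize}
\item The running coupling is controlled on all scales, and is asymptotic to $2\pi/((2s+1)\log L)$ (Theorem~\ref{thm:flow}).
\item The low-lying eigenvalues of the transfer matrix are in bijection with the states of the free theory. Their $1/\log L$ corrections, averaged over states with the same quantum numbers, are explicit and do not depend on $g$ (Theorem~\ref{thm:gaps}). Formula \eqref{eq:GJS} is a special case.
\item The two-point functions of all spherical harmonics have the predicted logarithmic exponents (Theorem~\ref{thm:corr}).
\end{itemize}
The method is restricted to $r=1$, where all Goldstone fields are fermionic, and to sizes $L$ that are powers of a fixed integer.

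We proceed as follows. Section~\ref{sec:pert} computes the spectrum to first order in $g$ at fixed size. Section~\ref{sec:rg} constructs the renormalization group. Section~\ref{sec:gaps} uses it to show that the first-order result remains valid as $L\to\infty$ once $g$ is replaced by the running coupling. Section~\ref{sec:corr} treats correlation functions. Three technical lemmas are proved in the appendices.

Let us say what was known before. The one-loop anomalous dimensions of all fields were computed by Wegner for spheres \cite{wegner} and by Candu, Mitev and Schomerus for symmetric superspaces \cite{CMS}, and the exponent of the order parameter goes back to Polyakov \cite{polyakov}. Frahm and Martins studied the corrections in integrable $OSp(n|2m)$ chains \cite{FM,FM2}. Thus the one-loop amplitudes are not new as predictions; what is new is the proof that they govern the lattice model. For $s=1$ the model describes spanning forests with weight $-g$ per tree \cite{CJSSS}, and its flow was studied perturbatively and numerically in \cite{CJSSS,JSS,JS}. The closest rigorous results concern $s=1$ with the opposite sign of $g$. There the symmetry is unbroken in two dimensions \cite{BCHS}, and Bauerschmidt, Crawford and Helmuth \cite{BCH} proved that it is broken in dimension at least three, where the interaction is irrelevant by power counting. To our knowledge the marginal case treated here was open.

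Our tools come from constructive field theory. We use the Gaussian block-spin transformation of \cite{GK}, a block-spin kernel on the sphere like those used for $O(N)$ models \cite{HN}, and the tree formula for fermions \cite{lesniewski,GM}. Keeping the symmetry manifest at every step is also Balaban's strategy for $O(N)$ models \cite{balaban}. Finite-size corrections to a free energy were obtained by fermionic renormalization in \cite{GiM}.

\subsection{Definitions/Reminders}

\subsubsection{The orthosymplectic symmetry}

Fix $s\geq1$ and set $N=1-2s$. A point of the supersphere is $\phi=(z,\psi)$, where $\psi$ stands for $2s$ Grassmann variables $\psi^a,\bar\psi^a$, $a=1,\dots,s$, and
\[
\psi\cdot\psi'=\sum_a(\bar\psi^a\psi'^a+\bar\psi'^a\psi^a),\qquad z=(1-\psi\cdot\psi)^{1/2},\qquad \phi\cdot\phi'=zz'+\psi\cdot\psi'.
\]
As in \cite{GJS} we take the positive root. The point $\psi=0$ is called the pole. The superalgebra $osp(1|2s)$ acts by $sp(2s)$ rotations of $\psi$ and by the derivations $z\,\partial/\partial\psi^\alpha$, where $\alpha$ runs over the $2s$ components. It preserves $\phi\cdot\phi'$ and the measure $D\phi=z^{-1}d\psi$. We normalize $\int e^{-\bar\psi\psi}=1$ for each pair. The charges $Q=(Q_1,\dots,Q_s)$ generate the subgroup $U(1)^s$ that multiplies $\psi^a$ by a phase $u_a$ and $\bar\psi^a$ by $u_a^{-1}$.

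Finite-dimensional $osp(1|2s)$ modules are completely reducible. An irreducible one has the same weights, with multiplicities, as the $so(2s+1)$ module of the same highest weight \cite{RS}. By comparing weights, the algebra of functions of one spin is therefore $\bigoplus_{\ell=0}^s\mathcal H_\ell$, where $\mathcal H_\ell$ has the weights of $\bigwedge^\ell\mathbb C^{2s+1}$. The Laplacian takes the distinct values $-\ell(\ell+N-2)$ on these modules, and acts on functions of $z$ as $(1-z^2)\partial_z^2-(N-1)z\partial_z$. Hence the polynomial
\[
Y_\ell(z)={}_2F_1\!\left(-\ell,\ell+N-2;-s;\tfrac{1-z}{2}\right),\qquad Y_\ell(1)=1,\quad Y_\ell'(1)=\frac{\ell(\ell+N-2)}{N-1},
\]
belongs to $\mathcal H_\ell$, and $Y_\ell(\phi\cdot\phi')\in\mathcal H_\ell\otimes\mathcal H_\ell$. In particular $Y_1(z)=z$.

\subsubsection{The lattice $\sigma$-model}

We consider lattices $\Lambda=\Z^2/\mathbb L$, that is the plane, cylinders and tori, with the graph distance $|\cdot|$. Along each period the field may be twisted by an element of $U(1)^s$. Let $\Delta\geq0$ be minus the lattice Laplacian, and write $(\phi,\Delta\phi)=\sum\Delta(x,y)\phi_x\cdot\phi_y=\sum_{\langle xy\rangle}(\phi_x-\phi_y)^2$. The weight is $e^{-(\phi,\Delta\phi)/2g}\prod_xD\phi_x$, with $g>0$. Put $\psi=\sqrt g\,\chi$ and $\rho=\chi\cdot\chi$. Up to a constant per site, the partition function of a torus is
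\begin{equation}\label{eq:Z}
Z=\int d\chi\;e^{-\frac12(\chi,\Delta\chi)-V_0},\qquad V_0=\frac{(z,\Delta z)}{2g}+\sum_x\log z_x .
\end{equation}
A dot will always denote a first-order coefficient, which is independent of $g$. Thus
\begin{equation}\label{eq:V0}
V_0=g\dot V_0+O(g^2),\qquad \dot V_0=\tfrac18(\rho,\Delta\rho)-\tfrac12\sum_x\rho_x .
\end{equation}

\subsubsection{The scaled gaps}

The transfer matrix acts on functions of a ring of $L$ spins:
\[
(TF)(\chi)=\int\prod_x\frac{d\chi'_x}{z'_x}\,\exp\Big(-\frac1{2g}\sum_x\big[(\phi_x-\phi'_x)^2+(\phi'_x-\phi'_{x+1})^2\big]\Big)F(\chi').
\]
It is a finite matrix, polynomial in $g$, and it commutes with $osp(1|2s)$ and with the translation $P$. On the torus with periods $(L,0)$ and $(J,M)$, twisted by $u$ along the second one, we have $Z=\Str(uP^JT^M)$. The scaled gap of an eigenvalue $\lambda$ is
\[
X=-\frac{L}{2\pi}\log\frac{\lambda}{\lambda_0}\,.
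\]
As in \cite{GJS}, $\lambda_0$ is the leading singlet eigenvalue. We shall see that there is exactly one singlet among the $4^s$ eigenvalues of largest modulus. Eigenvalues are counted with algebraic multiplicity.

\section{The spectrum from perturbation theory}\label{sec:pert}

In this section $L$ is fixed and $g\to0$.

\subsection{The free theory}

For $p\in2\pi\Z/L$, $|p|\leq\pi$, define $\omega_p\geq0$ by $\cosh\omega_p=2-\cos p$. At $g=0$ the partition function is
\[
Z_0=\prod_{a,p}e^{M\omega_p}(1-x^+_{a,p})(1-x^-_{a,p}),\qquad x^\pm_{a,p}=(u_ae^{ipJ})^{\pm1}e^{-M\omega_p}.
\]
The eigenvalues of $T_0=T|_{g=0}$ are thus labelled by occupation numbers $n^\pm_{a,p}\in\{0,1\}$. The mode $(\pm,a,p)$ has charge $\pm1$, momentum $\pm p$ and energy $\omega_p=|p|+O(|p|^3)$.

For such a free state, let $2\pi h/L$ and $-2\pi\bar h/L$ be the total momenta of the modes with positive and with negative momentum. Split the charges as $Q_a=Q_a^R+Q_a^L+q_a$ according to positive, negative and zero momentum. We define the amplitude of the state by
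\begin{equation}\label{eq:amp}
\boxed{\mathcal A=\sum_{a=1}^s\Big[(Q_a^R-Q_a^L)^2-Q_a^2-q_a^2\Big]-2s^2\,.}
\end{equation}

\subsection{Correction to the energy levels}

\begin{lemma}\label{lem:first}
Fix $(h,\bar h,Q)$ and take $L$ large. The mean of $-\frac L{2\pi}\log\lambda$, over the eigenvalues that emanate from the free states with these labels, has derivative
\[
C(L)+\frac{\overline{\mathcal A}}{8\pi}+O(L^{-2})
\]
at $g=0$. Here $\overline{\mathcal A}$ is the mean of $\mathcal A$ over these states, and $C(L)$ does not depend on the labels.
\end{lemma}

\begin{proof}
Take all $u_a\neq1$. Let $\langle\cdot\rangle$ be the average over occupation numbers with the signed weights that occur in $Z_0$. The $n^\pm_{a,p}$ are then independent, with means $\nu^\pm=-x^\pm/(1-x^\pm)$. Summing over images, the propagator of one flavour is, for $|t|\leq1$,
\[
G(x,t)=\frac1L\sum_p\frac{e^{ipx}}{2\sinh\omega_p}\Big(e^{-\omega_p|t|}-\nu^+_pe^{-\omega_pt}-\nu^-_pe^{\omega_pt}\Big),
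\]
where the term $p=0$ is a limit. Write $G(\pm e_\mu)=G(0)-d_\mu/2\pm ij_\mu$. Then $d_1+d_2=1$, since $\Delta G=\delta$, and
\[
j_2^2=-\frac{\langle Q\rangle^2}{4L^2},\qquad j_1^2=\frac{\langle\tilde Q\rangle^2}{4L^2},\qquad d_1=\tfrac12+\langle\Theta\rangle,
\]
where
\[
\tilde Q=\sum_{p\neq0}\frac{\sin p}{\sinh\omega_p}(n_p^++n_p^-),\qquad
\Theta=\frac1L\sum_p\tanh\frac{\omega_p}2\,(1-n_p^+-n_p^-)-\frac12 .
\]
Wick's rule gives $\E\rho_x=-2\sum_aG_a(0)$ and $\operatorname{Cov}(\rho_x,\rho_y)=-4\sum_aG_a(x-y)G_a(y-x)$. The terms containing $G_a(0)$ cancel in \eqref{eq:V0}, which leaves
\begin{equation}\label{eq:EV}
\E\dot V_0=LM\sum_{a,\mu}\Big(\frac{d_{a,\mu}^2}4+j_{a,\mu}^2\Big)
=LM\sum_a\Big(\frac18+\frac{\langle\Theta_a\rangle^2}2+\frac{\langle\tilde Q_a\rangle^2-\langle Q_a\rangle^2}{4L^2}\Big).
\end{equation}
Write each squared mean as a mean square minus a variance. The variances of the modes $p\neq0$ cancel, because
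$\sin^2p/\sinh^2\omega_p=1-2\tanh^2(\omega_p/2)$.
The variance of $q_a$ is $2/((1-u_a)(1-u_a^{-1}))=\langle1-q_a^2\rangle$. Hence $dZ/dg=-MZ_0\langle\mathcal O\rangle$ at $g=0$, with
\[
\mathcal O=\sum_a\Big(\frac L8+\frac{L\Theta_a^2}2+\frac{\tilde Q_a^2-Q_a^2+1-q_a^2}{4L}\Big).
\]

On the other hand $dZ/dg=M\Str(uP^JT_0^{M-1}\dot T)$. Let $\Pi$ be the spectral projector of $T_0$ for an eigenvalue $\mu$, in a sector of given charges and momentum. Then $\mu^{-M}\Tr(\Pi T_0^{M-1}\dot T)$ is a polynomial in $M$, and its value at $M=0$ is the derivative of $\sum\log\lambda$ over the eigenvalues that emanate from $\mu$. Comparing the two expressions for all $u,J,M$, this derivative is $-\sum\mathcal O$ over the corresponding free states.

At fixed $h,\bar h$ we have $\tilde Q_a=Q_a^R-Q_a^L+O(L^{-2})$. Also $\Theta_a=O(L^{-2})$, because $L^{-1}\sum_p\tanh(\omega_p/2)$ is a trapezoidal sum for the value $d_1=1/2$ in the plane. The claim follows.
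\end{proof}

\section{The renormalization group}\label{sec:rg}

\subsection{General strategy}

The field has dimension zero, so power counting allows a mass term and several marginal terms. We choose a block-spin transformation that commutes with $osp(1|2s)$, which leaves $g$ as the only coupling that does not contract. We then find its beta function indirectly, by comparing two partition functions with bare perturbation theory.

\subsection{Norms}

A \emph{rooted function} is a series $f=\sum_Xf_X\chi^X$ over monomials, together with a site called its root. Its constant term is $f(0)$. Let $\tau(X)$ be the number of edges of the smallest connected subgraph that contains the root and the sites of $X$. Put
\[
|f|_\eta=\sum_X|f_X|\,\eta^{\deg X}e^{\kappa\tau(X)} .
\]
This is an algebra norm. An \emph{action} $F$ is the sum of all translates of a rooted function, called a density, and $\|F\|_\eta$ is the infimum of $|f|_\eta$ over its densities. The actions that occur in exponents are even and invariant under $U(1)^s$. We usually omit the index $\eta$. If $\tilde\Lambda\to\Lambda$ is a covering, substituting twisted periodic fields defines a map $\pi$ from functions on $\tilde\Lambda$ to functions on $\Lambda$. It does not increase norms.

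In the plane, let $F_n$ be the part of $F$ of degree $n$ and let $\partial^\alpha=\sum_x\partial/\partial\chi_x^\alpha$. The seminorm
\[
[F]=\sum_{n\geq1}\frac\eta n\sum_\alpha\|\partial^\alpha F_n\|\leq\|F\|
\]
measures the failure of invariance under shifts of $\chi$. If $F$ is $osp(1|2s)$ invariant at coupling $g$, then $\partial^\alpha F=\sum_x(1-z_x)\partial F/\partial\chi_x^\alpha$. Expand $1-z_x$ in powers of $g\rho_x$. The coefficients are at most $1$, $|\rho|=2s\eta^2$, and the derivatives of $F_m$ cost a factor $m/\eta$ with $m<n$. This gives, for $4s\eta^2g\leq1$,
\begin{equation}\label{eq:ward}
\partial^\alpha F_2=0,\qquad [F]\leq4s\eta^2g\,\|F\| .
\end{equation}

\subsection{The Gaussian transformation}

Let $b$ be a large odd integer. Cut $\Z^2$ into $b\times b$ blocks centred at the points $by$, and write $[x]=y$ for the block of $x$. Let $B$ be the block average. Starting from $\Delta_0=\Delta$, define
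\[
\Gamma_k=(\Delta_k+B^TB)^{-1},\qquad H_k=\Gamma_kB^T,\qquad \Delta_{k+1}=1-B\Gamma_kB^T .
\]
With $\chi=H_k\chi'+\zeta$ we then have
\begin{equation}\label{eq:square}
(\chi,\Delta_k\chi)+(\chi'-B\chi,\chi'-B\chi)=(\chi',\Delta_{k+1}\chi')+(\zeta,\Gamma_k^{-1}\zeta).
\end{equation}
Since $\Delta_{k+1}^{-1}=1+B\Delta_k^{-1}B^T$ and $BB^T=b^{-2}$,
\begin{equation}\label{eq:cov}
\Delta_k^{-1}=v_k+B^k\Delta^{-1}(B^k)^T,\qquad v_k=\sum_{j<k}b^{-2j}\leq2 .
\end{equation}
On cylinders and tori these operators are the twisted periodizations of the planar ones.

\begin{lemma}\label{lem:gauss}
There are $\kappa>0$ and $C_0\geq1$, independent of $b$ and $k$, with the following properties. The symbol $\hat\Delta_k(p)=p^2+O(p^4)$ is at least $p^2/C_0$ on $[-\pi,\pi]^2$, and $\sum_y|\Delta_k(0,y)|e^{4\kappa|y|}\leq C_0$. For neighbours $x,x'$,
\[
\sum_y|H_k(x,y)|e^{4\kappa|y-[x]|}\leq C_0,\qquad \sum_y|H_k(x,y)-H_k(x',y)|e^{4\kappa|y-[x]|}\leq\frac{C_0}b .
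\]
If $w$ is a convolution kernel with $\hat w(p)=O(p^4)$, then
\[
\sum_y|(H_k^TwH_k)(0,y)|e^{4\kappa|y|}\leq\frac{C_0}{b^2}\sum_x|w(x)|e^{\kappa|x|}.
\]
Finally $\sum_{x'}|\Gamma_k(x,x')|e^{4\kappa|[x]-[x']|}\leq C_b$, where $C_b\geq1$ depends only on $b$.
\end{lemma}
\begin{proof}See Appendix~\ref{app:gauss}.\end{proof}

We fix this $\kappa$. We regard $\zeta_x$ as a variable at the coarse site $[x]$. For functions of $(\chi',\zeta)$ on the coarse lattice, $|\cdot|'$ and $\|\cdot\|'$ denote the norms with weight $4\eta$ for $\chi'$, weight $\eta/4$ for $\zeta$, and $2\kappa$ in place of $\kappa$. An even action in the plane is called \emph{normalized} if it has no constant term and its quadratic part is $\frac12(\chi,w\chi)$ with $\hat w(p)=O(p^4)$.

\begin{lemma}\label{lem:subst}
For $b$ large, the following hold with $C$ independent of $b$, $\eta$ and $k$.
\begin{enumerate}
\item[(i)] On every lattice, $|f(H_k\chi'+\zeta)|'\leq C|f|$ and $\|F(H_k\chi'+\zeta)\|'\leq Cb^2\|F\|$.
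\item[(ii)] In the plane, if $f$ vanishes on constant fields, then $|f(H_k\chi')|'\leq Cb^{-1}|f|$.
\item[(iii)] If $F$ is normalized, then $\|F(H_k\chi')\|'\leq Cb^{-1}\|F\|+Cb^2[F]$.
\end{enumerate}
\end{lemma}
\begin{proof}See Appendix~\ref{app:subst}.\end{proof}

Let $\E_k$ be the Gaussian integral over $\zeta$ with covariance $\Gamma_k$. We write $\E_k^T(f;V^{p})$ for the joint cumulant of $f$ and $p$ copies of $V$.

\begin{lemma}\label{lem:cum}
Let $\eta\geq8\sqrt{2C_b}$. Let $V$ be an even action and $f,\tilde f$ rooted functions of $(\chi',\zeta)$. Put $\beta_p=Cp!\,(C\|V\|')^p|f-f(0)|'$, where $C$ depends only on $C_b$.
\begin{enumerate}
\item[(i)] $|\E_kf-f_{\zeta=0}|'\leq16C_b\eta^{-2}|f|'$, and $|\E_k^T(f;V^p)|'\leq\beta_p$ for $p\geq1$.
\item[(ii)] If the two roots are at distance $d$, then $|\E_k^T(f;\tilde f;V^p)|_{4\eta}\leq e^{-\kappa d}\beta_p|\tilde f-\tilde f(0)|'$ for $p\geq0$.
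\item[(iii)] Suppose that the nontrivial deck translations of a covering of coarse lattices have length at least $R$. Then
$|\E_k^T(\pi f;(\pi V)^p)-\pi\E_k^T(f;V^p)|_{4\eta}\leq e^{-\kappa R/4}\beta_p$ for $p\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}See Appendix~\ref{app:cum}.\end{proof}

In particular $-\log\E_ke^{-V}$ is an analytic function of $V$ for $\|V\|'$ small. On infinite lattices we define it by its cumulant series.

\subsection{The flow in the plane}

Let $g_0=g$. After $k$ steps we use the variable $\chi=\psi/\sqrt{g_k}$, and the weight is
\begin{equation}\label{eq:weight}
e^{-(\phi,\Delta_k\phi)/2g_k-W_k}\prod_xD\phi_x\ \propto\ e^{-\frac12(\chi,\Delta_k\chi)-V_k}\,d\chi,\qquad V_k=W_k+\frac{(z,\Delta_kz)}{2g_k}+\sum_x\log z_x,
\end{equation}
with $W_0=0$. Let $\hat\phi_y=(B\phi)_y/((B\phi)_y\cdot(B\phi)_y)^{1/2}$. This is a point of the supersphere that transforms covariantly. Hence
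\[
\int D\phi'_y\;e^{-(\phi'_y-\hat\phi_y)^2/2g_k}
\]
is a number independent of $\phi$, and it is nonzero for small $g_k$. We insert this integral for each block and integrate over $\phi$. With $\psi'=\sqrt{g_k}\chi'$,
\[
\sum_y\frac{(\phi'_y-\hat\phi_y)^2}{2g_k}=\tfrac12(\chi'-B\chi,\chi'-B\chi)+U,
\]
where $U$ is a sum of one-block terms, polynomial in $g_k$ and zero at $g_k=0$. By \eqref{eq:square}, the new action relative to $\prod D\phi'_y$ is
\begin{equation}\label{eq:step}
\tfrac12(\chi',\Delta_{k+1}\chi')+\tilde V,\qquad \tilde V=-\log\E_k\,e^{-(V_k+U)(H_k\chi'+\zeta,\,\chi')} .
\end{equation}
On a periodic torus this action is $osp(1|2s)$ invariant by construction if the old one is. By Lemma~\ref{lem:cum}(iii) the coefficients converge as the torus grows, so the same holds in the plane. The lattice symmetries are preserved as well.

For an action $F$ in the plane, let $\epsilon(F)$ be its constant term per site and $\delta(F)$ the coefficient of $p^2$ in the symbol $\hat w$ of its quadratic part. Put $\epsilon_k=\epsilon(\tilde V)$ and $\delta_k=\delta(\tilde V)$. We recover the form \eqref{eq:weight} with
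\begin{equation}\label{eq:new}
g_{k+1}=\frac{g_k}{1+\delta_k},\qquad V_{k+1}=\tilde V+\sum_y(\log z'_y-\epsilon_k)-\frac{\delta_k}2(\chi',\Delta_{k+1}\chi'),
\end{equation}
where $V_{k+1}$ is expressed in the variable $(1+\delta_k)^{1/2}\chi'$. The resulting $W_{k+1}$ is invariant. It is also normalized: the mass term vanishes by \eqref{eq:ward}, the $p^2$ term has been removed, and the other terms of order less than four vanish by lattice symmetry.

\begin{lemma}\label{lem:flow}
Take $b$ large and then $\eta$ large. As long as $g_0,\dots,g_k$ are small enough,
\[
W_k=g_k\dot W_k+O(g_k^2),\qquad \delta_k=c_kg_k+O(g_k^2).
\]
Here $\dot W_k$ and $c_k$ are independent of $g$. They and the constants in the errors are bounded uniformly in $k$.
\end{lemma}

\begin{proof}
For $F'=\E_kF(H_k\chi'+\zeta)$ put $\mathcal L_kF=F'-\sum_y\epsilon(F')-\frac12\delta(F')(\chi',\Delta_{k+1}\chi')$. By Lemma~\ref{lem:gauss}, the subtractions multiply the norm by a constant independent of $b$ and $\eta$. For normalized $F$, Lemmas~\ref{lem:subst} and \ref{lem:cum}(i) therefore give
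\begin{equation}\label{eq:contr}
\|\mathcal L_kF\|_{4\eta}\leq C\Big(\frac1b+\frac{b^2C_b}{\eta^2}\Big)\|F\|+Cb^2[F]\leq\tfrac14\|F\|+Cb^2[F].
\end{equation}
From now on constants may depend on $b$ and $\eta$.

The action $V_k+U-W_k$ equals $g_k$ times a bounded action independent of $g$, plus $O(g_k^2)$. Rescaling the field changes an action $F$ by $O(|\delta_k|\,\|F\|_{4\eta})$ in the norm of weight $2\eta$. By Lemma~\ref{lem:cum}(i) we obtain, in that norm,
\[
W_{k+1}=\mathcal L_kW_k+g_kS_k+O(g_k^2+\|W_k\|^2),\qquad
\delta_k=\delta(\E_kW_k)+g_ks_k+O(g_k^2+\|W_k\|^2),
\]
where $S_k$ and $s_k$ are bounded and independent of $g$. By \eqref{eq:ward} and \eqref{eq:contr}, induction gives $\|W_k\|\leq Cg_k$ and $\delta_k=O(g_k)$.

Letting $g\to0$ at fixed $k$, we see that $W_k/g$ has a limit $\dot W_k$, and $\dot W_{k+1}=\mathcal L_k\dot W_k+S_k$. This limit is normalized and bounded uniformly in $k$, and $[\dot W_k]=0$. The difference $F_k=W_k-g_k\dot W_k$ is thus normalized, with $[F_k]=O(g_k^2)$. Hence $\|F_{k+1}\|\leq\frac14\|F_k\|+Cg_k^2$, and $\|F_k\|=O(g_k^2)$. The formula for $\delta_k$ follows.
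\end{proof}

\subsection{Cylinders and tori}

On a lattice $\Lambda$ with periods in $b^k\Z^2$ we define $V_j^\Lambda$, for $j\leq k$, by \eqref{eq:step} and \eqref{eq:new}, using the \emph{planar} numbers $\epsilon_j$ and $\delta_j$. On a torus this gives the exact identity
\begin{equation}\label{eq:Zk}
Z=\mathcal N_k^{|\Lambda|}\prod_{j<k}(\det\Gamma_j^\Lambda)^{-1}\int d\chi\;e^{-\frac12(\chi,\Delta_k\chi)-V_k^\Lambda}.
\end{equation}
The determinants include the product over flavours and do not depend on $g$. The number $\mathcal N_k>0$ is continuous in $g$, equals $1$ at $g=0$, and depends neither on $\Lambda$ nor on the twist.

\begin{lemma}\label{lem:quot}
There is a constant $R_*$ with the following property. Let $\tilde\Lambda\to\Lambda$ be a covering, and let $R_j$ be the length of its shortest nontrivial deck translation after $j$ steps. Assume that $R_k\geq R_*$ and that $\|V_j^{\tilde\Lambda}\|=O(g_j)$ for $j\leq k$. Then
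\[
\|V_k^\Lambda-\pi V_k^{\tilde\Lambda}\|\leq Cg_ke^{-\kappa R_k/4}.
\]
If $\tilde\Lambda=\Z^2$, then moreover $V_k^\Lambda=g_k\dot V_k^\Lambda+O(g_k^2)$, with $\dot V_k^\Lambda$ bounded and independent of $g$.
\end{lemma}

\begin{proof}
Put $D_j=V_j^\Lambda-\pi V_j^{\tilde\Lambda}$, so that $D_0=0$. The step is Lipschitz in the action, and Lemma~\ref{lem:cum}(iii) bounds its failure to commute with $\pi$. Hence
\[
\|D_{j+1}\|_{2\eta}\leq C\|D_j\|+Cg_je^{-\kappa R_{j+1}/4}.
\]
Since $R_j=bR_{j+1}$, the first claim follows by induction if $R_*$ is large.

For the second claim, let $\dot D_j$ solve the linearized recursion. The terms omitted by linearizing are $O(g_j\|D_j\|)+O(g_j^2e^{-\kappa R_{j+1}/4})$, because Lemma~\ref{lem:cum}(iii) holds order by order. Thus $D_j-g_j\dot D_j$ obeys the same inequality with $g_j^2$ in place of $g_j$. We conclude with Lemma~\ref{lem:flow}.
\end{proof}

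Each step turns bounds at weight $\eta$ into bounds at weight $2\eta$, and this is true for every sufficiently large $\eta$. We may use it during the last $i$ steps. Therefore Lemma~\ref{lem:quot} also holds at weight $2^i\eta$, with constants depending on $i$, once $k\geq i$ and $g_k$ is small enough in terms of $i$.

\subsection{The running coupling}

\begin{theorem}[Infrared freedom]\label{thm:flow}
For every large odd $b$ there is $g_{\max}>0$ such that, for $0<g\leq g_{\max}$, the flow is defined for all $k$ and
\begin{equation}\label{eq:running}
\boxed{\frac1{g_k}=\frac1g+\frac{2s+1}{2\pi}\log b^k+O\big(1+\log(1+gk)\big)\,.}
\end{equation}
\end{theorem}

\begin{proof}
Fix a power $L_*\geq R_*$ of $b$, and consider the square torus of side $L=L_*b^k$. Let $Z_A$ and $Z_P$ be its partition functions with antiperiodic and periodic conditions in both directions. In the periodic case the symmetry allows us to fix one spin at the pole, as in \cite{hasenfratz}. This produces the factor $\int d\chi\,z^{-1}$, a nonzero constant times $g^s$. Doing the same after $k$ steps produces $g_k^s$ instead. The remaining integrals in \eqref{eq:Zk} involve at most $L_*^2$ sites and have uniformly nondegenerate Gaussian parts. So, for $g$ small at fixed $k$,
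\[
\log\Big|\frac{Z_P}{g^sZ_A}\Big|=\text{const}+s\log\frac{g_k}g+O(g_k),
\]
where the constant is independent of $g$ and the error is uniform in $k$. The derivative at $g=0$ is therefore $-s\sum_{j<k}c_j+O(1)$.

The same derivative equals $\E_A\dot V_0-\E_P\dot V_0$. In the antiperiodic case $j_\mu=0$ and $d_\mu=1/2$, so the first equality in \eqref{eq:EV} gives $\E_A\dot V_0=sL^2/8$.

In the periodic case let $G_L$ be the Green function with zero mean, and $a(x)=G_L(0)-G_L(x)$. The field fixed at the origin has covariance $G_{xy}=a(x)+a(y)-a(x-y)$. For neighbours $x,y$, with $d=2a(e_1)=(1-L^{-2})/2$, Wick's rule gives
\[
\E_P(\rho_x-\rho_y)^2=N(N-1)(G_{xx}-G_{yy})^2+2(N-1)d\,(G_{xx}+G_{yy})-(N-1)d^2 ,
\]
and $\E_P\rho_x=(N-1)G_{xx}$. We have $\sum_xa(x)=L^2G_L(0)$ and $(a,\Delta a)=G_L(0)$. Summing,
\[
\E_P\dot V_0=\tfrac12(N-1)(N-2)G_L(0)+\frac{sL^2}8+O(1).
\]
Now $\frac12(N-1)(N-2)=s(2s+1)$ and $G_L(0)=\frac1{2\pi}\log L+O(1)$. Hence
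\begin{equation}\label{eq:sumc}
\sum_{j<k}c_j=\bar c\,k+O(1),\qquad \bar c=\frac{2s+1}{2\pi}\log b .
\end{equation}
This identity does not involve $g$.

Now fix a small $g$. As long as $g_j\leq2g$ for $j<k$, Lemma~\ref{lem:flow} and \eqref{eq:sumc} give
\[
\frac1{g_k}=\frac1g+\bar ck+O\Big(1+\sum_{j<k}g_j\Big).
\]
The error is at most $\frac12(1/g+\bar ck)$. Thus $g_k\leq2g/(1+\bar cgk)$, and the induction continues for all $k$. Summing this bound gives \eqref{eq:running}.
\end{proof}

\section{The spectrum from the transfer matrix}\label{sec:gaps}

\begin{theorem}[Scaled gaps]\label{thm:gaps}
Fix $0<g\leq g_{\max}$ and a non-integer $E>0$, and let $L\to\infty$ through the powers of $b$. For $L$ large, the eigenvalues of $T$ with $\operatorname{Re}X<E$ fall into groups labelled by $(h,\bar h,Q)$ with $h+\bar h<E$. A group has as many members as there are free states with its labels. Its members have charges $Q$ and momentum $2\pi(h-\bar h)/L$, and each satisfies $X\to h+\bar h$. Their mean is
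\begin{equation}\label{eq:main}
\boxed{\overline X=h+\bar h+\frac{\overline{\mathcal A}}{4(2s+1)\log L}+O\Big(\frac{\log\log L}{\log^2L}\Big)\,.}
\end{equation}
\end{theorem}

The matrix $T$ is not Hermitian and $T_0$ has Jordan blocks. The partition function at fixed aspect ratio is therefore not enough to locate the eigenvalues. We shall identify them as the zeros of a determinant built from the effective action.

\subsection{Reduction to a chain}

Write $L=L_*b^k$, where $L_*\geq R_*$ is a large fixed power of $b$ with $L_*>2E$ and $2\pi E/L_*<\kappa/16$. Let $V$ be the action $V_k$ on the infinite cylinder. By Lemma~\ref{lem:quot} and the remark after it, $V$ has a density
\begin{equation}\label{eq:density}
f=g_k\dot f+O(g_k^2)
\end{equation}
at any fixed weight $\eta'$, once $k$ is large. This is uniform in $g\in(0,g_{\max}]$, since $g_k=O(1/k)$.

Take the torus with $J=b^kJ_*$, $M=b^kM_*$ and all $u_a\neq1$. We call a set of $b^k$ rows that forms one coarse row a \emph{slab}. Dividing \eqref{eq:Zk} by its value at $g=0$ and applying Lemma~\ref{lem:quot} to the covering by the cylinder, we get for large $M_*$
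\begin{equation}\label{eq:chain}
Z=\mathcal N_k^{LM}Z_0\;\E\big[e^{-\pi V-D}\big],\qquad \|D\|_{\eta'}=O(e^{-\kappa M_*/4}).
\end{equation}
By \eqref{eq:cov}, the field under $\E$ is the block average $B^k\chi$ of the microscopic free field, plus an independent white noise of variance $v_k$.

We use the oscillator representation of the free field. For each flavour and each $p\neq0$, take canonical fermionic annihilators $c_+,c_-$ and put
\[
\chi_p=\frac{c_++c_-^\dagger}{\sqrt{2\sinh\omega_p}},\qquad \bar\chi_p=\frac{c_+^\dagger-c_-}{\sqrt{2\sinh\omega_p}},
\]
with transfer operator $e^{-\omega_p(c_+^\dagger c_++c_-^\dagger c_-)}$. The spatial mean of the field acts by multiplication on its own Grassmann algebra. Its transfer operator is $e^{\mathsf n/L}$, where $\mathsf n$ is a fixed nilpotent second-order derivative. Let $\mathsf T$ be the $b^k$-th power of the product of all these transfer operators, and let $\mu_0=e^{s\sum_p\omega_p}$. Then $\mu_0^{-M}Z_0\E[F]$ is the supertrace of $uP^J$ times the time-ordered operator of $F$.

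The propagation through $r$ slabs costs at most $e^{Cr/L_*}$ in norm, and we take $L_*$ so large that $C/L_*\leq\kappa/16$. The average of the field over $b^k$ consecutive sites of a row has squared operator norm at most
\[
C+\frac CL\sum_{p\neq0}\frac{\min(1,(b^kp)^{-2})}{|p|}\leq C(1+\log L_*).
\]
Choose $\eta'$ larger than this operator norm plus $\sqrt2$; the last term accounts for the noise, by Gram's inequality. Write $|F|_1=\sum|F_X|\eta'^{\deg X}$. After integrating the noise, a polynomial $F$ in the coarse fields of $r$ consecutive slabs becomes an operator with
\begin{equation}\label{eq:op}
\|\mathrm{op}(F)\|\leq e^{\kappa r/16}|F|_1 ,
\end{equation}
uniformly in $L$. Polynomials on adjacent disjoint sets of slabs give products of operators.

\subsection{The eigenvalues as zeros of a determinant}

Write $V=\sum_IV_I$, where $V_I$ collects the terms of the translates of $f$ whose sites and root span the interval $I$ of slabs. Expand $e^{-\pi V}=\prod_I(1+(e^{-V_I}-1))$. In each term, cut the circle of $M_*$ slabs at the bonds that no chosen interval covers. The sum of the terms with a given nonempty set of cuts factorizes over the arcs between the cuts. An arc of $r$ slabs receives a polynomial $F_r$, in which the chosen intervals cover all its $r-1$ inner bonds. Since $\sum_I|V_I|_1e^{\kappa(|I|-1)}\leq rL_*|f|_{\eta'}$ over the intervals in the arc,
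\begin{equation}\label{eq:arc}
|F_r-\delta_{r,1}|_1\leq e^{-\kappa(r-1)}\big(e^{rL_*|f|_{\eta'}}-1\big).
\end{equation}
Take $k$ so large that $L_*|f|_{\eta'}\leq\kappa/16$, and put $K(w)=\sum_{r\geq1}w^r\,\mathrm{op}(F_r)$. By \eqref{eq:op} and \eqref{eq:arc},
\begin{equation}\label{eq:K}
\|K(w)-w\mathsf T\|\leq CL_*|f|_{\eta'}\qquad\text{for }|w|\leq e^{\kappa/8}.
\end{equation}
The operator $K(w)$ commutes with $u$ and with $P^{b^k}$.

The terms without any cut have total norm at most $e^{-15\kappa M_*/16}$. The term $e^{-\pi V}(e^{-D}-1)$ has norm $O(M_*e^{-3\kappa M_*/16})$. A decomposition of the circle into arcs is a sequence of lengths together with a position of the origin in the first arc. Hence \eqref{eq:chain} becomes
\begin{equation}\label{eq:renewal}
\frac{\Str(uP^JT^M)}{(\mathcal N_k^L\mu_0)^M}=\text{coeff}_{w^{M_*}}\Str\Big(uP^J\,wK'(w)(1-K(w))^{-1}\Big)+O(M_*e^{-\kappa M_*/8}).
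\end{equation}
The constant in the error may depend on $L$, but not on $M_*$ or $u$.

By Fourier analysis in $u$ and $J_*$, we restrict \eqref{eq:renewal} to a sector with given $Q$ and a given eigenvalue of $P^{b^k}$. The fermion parity is constant in such a sector, so supertraces become traces. Multiply by $w^{M_*}$ and sum over $M_*$. The left side is a rational function with poles at the points
\[
w(\lambda)=(\mathcal N_k^L\mu_0/\lambda)^{b^k}.
\]
The right side is $-w\frac d{dw}\log\det(1-K(w))$ plus a function analytic in $|w|<e^{\kappa/8}$. Comparing residues, we conclude that \emph{in this disc the points $w(\lambda)$ are exactly the zeros of $\det(1-K(w))$, with multiplicities}.

\subsection{Proof of Theorem \ref{thm:gaps}}

At $f=0$ we have $K(w)=w\mathsf T$. The zeros in $|w|\leq e^{2\pi E/L_*}$ are then the points $e^{2\pi(h+\bar h)/L_*}+O(L^{-2})$, one for each free state with $h+\bar h<E$. Surround the limit points by small disjoint discs. The operator $\mathsf T$ is the tensor product of a diagonal contraction and a bounded unipotent matrix of fixed size. Hence $(1-w\mathsf T)^{-1}$ is bounded uniformly in $L$ for $|w|\leq e^{2\pi E/L_*}$ outside the discs.

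By \eqref{eq:K}, $1-K(w)$ is invertible there for all densities in a ball whose radius does not depend on $L$. In each sector, each disc then contains as many zeros as at $f=0$, and there are no others. This applies to \eqref{eq:density} for large $L$, however small the discs.

It also applies uniformly to all couplings between $0$ and $g$. The zeros in a disc therefore come from the eigenvalues that emanate from the corresponding free states, and by continuity these eigenvalues keep their momenta. Since $L_*>2E$, a disc and a sector determine $(h,\bar h,Q)$. Continuity also fixes the branch in
\[
\frac{L_*}{2\pi}\log w(\lambda)=-\frac L{2\pi}\log\lambda+\frac L{2\pi}\log(\mathcal N_k^L\mu_0).
\]

The sum of $\log w$ over the zeros in one disc and one sector is
\[
\Sigma(f)=\frac1{2\pi i}\oint\log w\;d\log\det(1-K(w)).
\]
It is analytic in $f$ on the ball. It is bounded uniformly in $L$, because the number of zeros is bounded. Cauchy's estimate and \eqref{eq:density} give
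\[
\Sigma(f)=\Sigma(0)+g_k\,\Sigma'(0)\dot f+O(g_k^2).
\]
The coefficient $\Sigma'(0)\dot f$ does not depend on $g$. We may thus compute it by letting $g\to0$ at fixed $L$, where $g_k=g+O(g^2)$ and Lemma~\ref{lem:first} applies. So in each group the mean of $-\frac L{2\pi}\log\lambda$ is
\begin{equation}\label{eq:mean}
C(L,g)+h+\bar h+\frac{g_k}{8\pi}\,\overline{\mathcal A}+O(g_k^2+L^{-2}),
\end{equation}
with $C(L,g)$ common to all groups.

It remains to locate $\lambda_0$. The generalized eigenspaces with $h=\bar h=0$ form an $osp(1|2s)$ module with the weights of one spin. This module is therefore $\bigoplus_\ell\mathcal H_\ell$, and $T$ is a scalar $\lambda_\ell$ on each summand. Write $-\frac L{2\pi}\log\lambda_\ell=C(L,g)+g_ky_\ell/8\pi$. Take the charge vector with $j$ entries equal to $1$ and $r=s-j$ entries equal to $0$. Its multiplicity in $\mathcal H_{j+i}$ is $\binom r{\lfloor i/2\rfloor}$, and its $2^r$ free states all have $\mathcal A=-2j-2s^2$. So \eqref{eq:mean} gives, at fixed $g$, the triangular system
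\[
\sum_{i=0}^r\binom r{\lfloor i/2\rfloor}y_{j+i}=-2^r(2j+2s^2)+O(g_k),\qquad j=0,\dots,s.
\]
Its solution is
\begin{equation}\label{eq:y}
y_\ell=2(s+\tfrac12-\ell)^2-2(s+\tfrac12)^2+O(g_k)=-2\ell(2s+1-\ell)+O(g_k).
\end{equation}
To check this, extend the sum to $0\leq i\leq2r+1$ by the symmetry $i\to2r+1-i$. The weights $2^{-r-1}\binom r{\lfloor i/2\rfloor}$ are then the law of twice a binomial variable plus a fair coin, with mean $r+\frac12$ and variance $r+\frac14$.

In particular $y_0=O(g_k)$. Subtracting the singlet from \eqref{eq:mean} and inserting \eqref{eq:running} proves \eqref{eq:main}.\qed

\subsection{Individual gaps}

The following gaps hold with the error of \eqref{eq:main} and without any averaging. By \eqref{eq:y}, the multiplets of fields without derivatives have
\[
\boxed{X_\ell\simeq-\frac{\ell(2s+1-\ell)}{2(2s+1)\log L}\,,\qquad \ell=0,\dots,s\,.}
\]
This is the mini-superspace formula stated in the conclusion of \cite{GJS}, at $r=1$.

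Next take $Q_a=2m_a+1$ for all $a$, with $m_a\geq0$. There is a unique lowest free state, in which $q_a=1$ and $Q_a^R=Q_a^L=m_a$. The leading eigenvalue of this sector thus has
\[
\boxed{X\simeq\sum_am_a(m_a+1)-\frac{\sum_am_a(m_a+1)+\frac12s(s+1)}{(2s+1)\log L}\,.}
\]

Finally let $s=1$, $h=m(m+1)/2$, $\bar h=\bar m(\bar m+1)/2$ and $Q=m+\bar m+1$. The exclusion principle gives $Q^R\leq m$ and $Q^L\leq\bar m$, so there is again a single state. It has $\mathcal A=-4m\bar m-2(m+\bar m)-4$, and \eqref{eq:main} is exactly \eqref{eq:GJS}.

\section{Two-point functions and symmetry breaking}\label{sec:corr}

\subsection{The flow of an observable}

One step maps an observable $f$ rooted at $x$ to
\[
\mathcal T_kf=\E_k[fe^{-V_k-U}]\big/\E_k[e^{-V_k-U}],
\]
rooted at $[x]$ and written in the rescaled field. This map is linear, fixes constants and preserves expectation values. It commutes with $osp(1|2s)$, by the argument given after \eqref{eq:step}. By Lemma~\ref{lem:cum}(i), it differs from $\E_kf(H_k\chi'+\zeta)$ by $O(g_k|f-f(0)|)$.

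Let $\Loc f$ be obtained by setting all spins equal to the spin at the root. This map does not increase the norm and commutes with the symmetry. With $b$ and then $\eta$ large, Lemmas~\ref{lem:subst} and \ref{lem:cum}(i) give
\begin{equation}\label{eq:obscontr}
|(1-\Loc)\mathcal T_kr|\leq\tfrac14|r|\qquad\text{if }\Loc r=0 .
\end{equation}

Let $f_k$ be the image of $f$ after $k$ steps in the plane, and $f_k^\Lambda$ its image on the square torus of side $L_*b^k$. Here $L_*$ is fixed as in the proof of Theorem~\ref{thm:flow}. By Lemmas~\ref{lem:cum}(iii) and \ref{lem:quot},
\[
|f_{j+1}^\Lambda-\pi f_{j+1}|\leq C|f_j^\Lambda-\pi f_j|+Ce^{-\kappa R_{j+1}/4}|f_j-f_j(0)|,\qquad R_j=L_*b^{k-j}.
\]
The last integral involves only $L_*^2$ sites. Consequently
\begin{equation}\label{eq:expect}
\langle f\rangle=f_k(0)+O\Big(\sum_{j\leq k}4^{j-k}|f_j-f_j(0)|\Big).
\end{equation}
This holds on the antiperiodic torus. It also holds on the periodic torus when $f$ is invariant, since one spin can then be fixed at the pole.

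Put
\[
\gamma_\ell=\frac{\ell(2s+1-\ell)}{2s+1}=\frac{\ell(\ell+N-2)}{N-2}\,.
\]

\begin{lemma}\label{lem:obs}
For each site $x$ there are numbers $A_k=(1+O(g))(g/g_k)^{\gamma_\ell/2}$ with the following property. The image of $Y_\ell(z_x)$ after $k$ steps is $A_k(1+O(g_k))$ in norm. If $f\in\mathcal H_\ell$ vanishes at the pole, the image of $f(\phi_x)$ has norm $O(A_k\sqrt{g_k})$. The errors are uniform in $x$ and $k$.
\end{lemma}

\begin{proof}
The map $f\mapsto\Loc f_k$ intertwines $\mathcal H_\ell$ with the functions of one spin. By Schur's lemma it is multiplication by a number $A_k$. Write $f_k=A_k(f+r_k)$ with $\Loc r_k=0$. Then
\[
r_{k+1}=\frac{A_k}{A_{k+1}}(1-\Loc)\mathcal T_k(f+r_k).
\]
First take $f=Y_\ell(z)=1-\frac12g_kY_\ell'(1)\rho+O(g_k^2)$. The ratio $A_{k+1}/A_k$ is the constant term of $\mathcal T_k(f+r_k)$. By \eqref{eq:obscontr} and induction, $|r_k|=O(g_k)$ and $A_{k+1}/A_k=1+O(g_k)$. Applying \eqref{eq:obscontr} to $r_k-g_k\dot r_k$, as in Lemma~\ref{lem:flow}, shows that this difference is $O(g_k^2)$. Thus
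\[
A_{k+1}/A_k=1+e_kg_k+O(g_k^2),
\]
with $e_k$ bounded and independent of $g$. If instead $f$ vanishes at the pole, then $|f|=O(\sqrt{g_k})$, and the same recursion gives $|r_k|=O(\sqrt{g_k})$.

On the antiperiodic torus, \eqref{eq:expect} now gives
\begin{equation}\label{eq:onept}
\langle Y_\ell(z_x)\rangle_A=A_k(1+O(g_k)).
\end{equation}
The derivative of the left side at $g=0$ is $-\frac12Y_\ell'(1)\E\rho=\frac12\ell(2s+1-\ell)G(0)$, where $G(0)=\frac1{2\pi}\log b^k+O(1)$. Hence $\sum_{j<k}e_j=\frac12\gamma_\ell\bar ck+O(1)$. By \eqref{eq:sumc}, the sequence $e_j-\frac12\gamma_\ell c_j$ has bounded partial sums. Moreover $|g_{j+1}-g_j|=O(g_j^2)$ and $\sum_jg_j^2=O(g)$. Summation by parts therefore gives
\[
\log A_k-\frac{\gamma_\ell}2\log\frac g{g_k}=\sum_{j<k}\big(e_j-\tfrac12\gamma_\ell c_j\big)g_j+O(g)=O(g).\qedhere
\]
\end{proof}

\subsection{The logarithmic exponents}

\begin{theorem}[Correlation functions]\label{thm:corr}
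Let $0<g\leq g_{\max}$ and $1\leq\ell\leq s$. The two-point functions on periodic square tori converge as $L\to\infty$ through the powers of $b$. Uniformly in $x\neq0$, the limit satisfies
\begin{equation}\label{eq:twopt}
\boxed{\langle Y_\ell(\phi_0\cdot\phi_x)\rangle=(1+O(g))\Big(1+\frac{2s+1}{2\pi}\,g\log|x|\Big)^{\gamma_\ell}.}
\end{equation}
On the antiperiodic torus, $\langle Y_\ell(z_0)\rangle_A=(1+O(g))\big(1+\frac{2s+1}{2\pi}g\log L\big)^{\gamma_\ell/2}$.
\end{theorem}

\begin{proof}
By \eqref{eq:running}, $g/g_k=(1+\bar cgk)(1+O(g))$. The last statement thus follows from \eqref{eq:onept}.

Let $\mathcal P_0=Y_\ell(\phi_0\cdot\phi_x)\in\mathcal H_\ell\otimes\mathcal H_\ell$. Setting either spin equal to the pole shows that
\[
\mathcal P_0=Y_\ell(z_0)Y_\ell(z_x)+\sum_if^i(\phi_0)\tilde f^i(\phi_x),
\]
where the $f^i,\tilde f^i\in\mathcal H_\ell$ vanish at the pole. Let $A_k$ and $\tilde A_k$ be the numbers of Lemma~\ref{lem:obs} for the sites $0$ and $x$. Let $x_k$ be the position of $x$ after $k$ steps, and let $j$ be the first step with $x_j=0$. Then $j=\log_b|x|+O(1)$.

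One step maps a product of two observables to the product of their images plus a connected term. By Lemmas~\ref{lem:cum}(ii) and \ref{lem:obs}, the connected terms created at step $k$ have norm $O(A_k\tilde A_kg_ke^{-\kappa|x_{k+1}|})$. Each later step multiplies their norm by at most a constant, whereas $|x_{k+1}|$ grows like $b^{j-k}$ as $k$ decreases. Their sum at step $j$ is thus $O(A_j\tilde A_jg_j)$. With Lemma~\ref{lem:obs}, the image of $\mathcal P_0$ satisfies
\[
|\mathcal P_j-A_j\tilde A_j|=O(A_j\tilde A_jg_j).
\]

The observable $\mathcal P_k$ is invariant, so $\Loc\mathcal P_k$ is the constant $\mathcal P_k(0)$. By \eqref{eq:obscontr}, $|\mathcal P_k-\mathcal P_k(0)|$ decreases by a factor $4$ at each further step. The constant $\mathcal P_k(0)$ changes by at most $C|\mathcal P_k-\mathcal P_k(0)|$. It therefore converges to $A_j\tilde A_j(1+O(g_j))$. By \eqref{eq:expect} this is also the limit of the expectations on tori, and \eqref{eq:twopt} follows.
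\end{proof}

The one-point function vanishes by symmetry on a periodic torus, while it diverges with the size on an antiperiodic one. In this sense the symmetry is spontaneously broken.

For $s=1$, $\langle\phi_0\cdot\phi_x\rangle$ is the normalized weight of the spanning forests in which $0$ and $x$ lie in the same tree, each tree having weight $-g$ \cite{CJSSS,BCHS}. Theorem~\ref{thm:corr} shows that this quantity grows like $(\log|x|)^{2/3}$.

\section{Conclusion}

For the $OSp(1|2s)$ lattice sigma model at weak coupling, the usual prescription of replacing the bare coupling by the running one in first-order perturbation theory is correct, with a controlled error. The amplitudes do not depend on the bare coupling. For $s=1$ they include the values \eqref{eq:GJS}, which \cite{GJS} matched with an integrable chain.

Several questions remain. Within a degenerate group we have in general determined only the mean correction. We have not treated strong coupling, or the integrable chains themselves. For $r\geq2$ the Goldstone fields include bosons, and Lemma~\ref{lem:cum} would have to be supplemented by an analysis of large fields. The loop soups of weight $0$ and $1$ studied in \cite{GJS} are therefore not covered.

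\appendix

\section{Proof of lemma \ref{lem:gauss}}\label{app:gauss}

For an odd integer $n$ put $\varphi_n(q)=\prod_\mu\frac{\sin(q_\mu/2)}{n\sin(q_\mu/2n)}$. Write $p_l=p+2\pi l$, with $l\in\Z^2$ and $|l_\mu|<n/2$. Let $p$ range over a small complex neighbourhood $\Omega$ of $[-\pi,\pi]^2$. Uniformly in $n$,
\[
|\varphi_n(p_l)|\leq C\theta_l,\qquad \theta_l=\prod_\mu(1+|l_\mu|)^{-1},
\]
and $\varphi_n(p)\geq(2/\pi)^2$ on $[-\pi,\pi]^2$.

First take $n=b^k$ and $D_l=n^2\hat\Delta(p_l/n)$. Then $|D_l|\geq c|l|^2$ on $\Omega$ for $l\neq0$. Equation \eqref{eq:cov} reads
\[
\hat\Delta_k(p)=\frac{D_0}{\varphi_n(p)^2+D_0\big(v_k+\sum_{l\neq0}\varphi_n(p_l)^2/D_l\big)}\,.
\]
The denominator is analytic and uniformly bounded on $\Omega$. It is bounded below for real $p$ and equals $1$ at $p=0$. By Cauchy's estimate it remains bounded below after shrinking $\Omega$, uniformly in $b$ and $k$. Thus $\hat\Delta_k$ is analytic and bounded in a fixed strip, is comparable to $p^2$ on $[-\pi,\pi]^2$, and equals $p^2+O(p^4)$ since it is even.

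Now take $n=b$, $\varphi_l=\varphi_b(p_l)$ and $D_l=b^2\hat\Delta_k(p_l/b)$. By the first part, $D_l$ differs from its value at $\operatorname{Re}p$ by $O(|l|\,|\operatorname{Im}p|)$ for $l\neq0$. So again $|D_l|\geq c|l|^2$ after shrinking $\Omega$. Put $S=1+\sum_{l\neq0}\varphi_l^2/D_l$. As before, $\varphi_0^2+D_0S$ is bounded above and below, and $\hat\Delta_{k+1}=D_0/(\varphi_0^2+D_0S)$.

The operator $H_k=\Delta_k^{-1}B^T\Delta_{k+1}$ maps $e^{ipy}$ to $\sum_l\hat H_le^{ip_lx/b}$, where
\[
\hat H_l=\varphi_l\hat\Delta_{k+1}/D_l,\qquad |\hat H_l|\leq C\theta_l(1+|l|)^{-2}\quad\text{on }\Omega .
\]
A lattice gradient in $x$ multiplies each term by $O((1+|l|)/b)$, and $\sum_l\theta_l/(1+|l|)<\infty$.

The symbol of $H_k^TwH_k$ is $b^2\sum_l\hat H_l^2\hat w(p_l/b)$. For large $b$, Taylor's formula gives
\[
|\hat w(p_l/b)|\leq Cb^{-4}(1+|l|)^4\sum_x|w(x)|e^{\kappa|x|},
\]
and $\sum_l\theta_l^2<\infty$.

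Finally, in the basis $e^{ip_lx/b}$ the matrix of $\Gamma_k$ is
\[
b^2\Big(\frac{\delta_{ll'}}{D_l}-\frac{\varphi_l\varphi_{l'}\hat\Delta_{k+1}}{D_lD_{l'}}\Big).
\]
Its $(0,0)$ entry is $b^2S/(\varphi_0^2+D_0S)$, so all its entries are analytic and bounded on $\Omega$.

Each kernel is the integral over $p$ of a periodic analytic function. Choose $\kappa$ so that the contour can be shifted to $|\operatorname{Im}p_\mu|=5\kappa$. All the bounds follow.\qed

\section{Proof of lemma \ref{lem:subst}}\label{app:subst}

The difficulty is that the weight of the field must increase from $\eta$ to $4\eta$ although the field has dimension zero. The gain comes from the exclusion principle.

(i) A monomial on a quotient lifts to the plane together with its minimal tree, so we may work in the plane. Consider a product of $n$ fields located on a tree of length $\tau$ that contains the root. Go around the tree by a walk of $2\tau$ steps, and cut the walk into at most $1+2\tau/\ell_0$ pieces of at most $\ell_0$ steps. Assign each field to a piece through its site. If the piece starts at $x_0$, write
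\[
\chi_x=(H_k\chi')_{x_0}+\big[(H_k\chi')_x-(H_k\chi')_{x_0}\big]+\zeta_x .
\]
The tree meets a connected set of at most $4(1+2\tau/b)$ blocks. Measuring distances from this set, the three terms have norms at most $4C_0\eta$, $4C_0\eta\ell_0/b$ and $\eta/4$.

Expand the product. A term vanishes if it contains more than $2s$ factors of the first kind from one piece. For any $t\geq1$ the norm is therefore at most
\[
t^{2s(1+2\tau/\ell_0)}\,e^{8\kappa(1+2\tau/b)}\,\eta^n\Big(\frac{4C_0}t+\frac{4C_0\ell_0}b+\frac14\Big)^n .
\]
Take $t=16C_0$, then $\ell_0$ with $t^{4s/\ell_0}\leq e^{\kappa/4}$, and $b\geq\max(64,16C_0\ell_0)$. The bound becomes
\begin{equation}\label{eq:pauli}
C\,(3\eta/4)^ne^{\kappa\tau/2}.
\end{equation}
This proves (i) for rooted functions. For actions there are $b^2$ roots per block.

Suppose now that $\zeta=0$ and that $i\leq3$ of the $n$ factors are differences $\chi_x-\chi_{x'}$ between sites of the tree. Each of them has norm at most $4C_0\eta\tau/b$, and \eqref{eq:pauli} applies to the others. The product then has norm at most
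\begin{equation}\label{eq:diff}
Cb^{-i}(3\eta/4)^ne^{\kappa\tau}.
\end{equation}

(ii) We have $f=f-\Loc f$. Moving the fields of a monomial to the root one at a time gives $n$ terms, each with one difference. Apply \eqref{eq:diff}, and note that $n(3/4)^n$ is bounded.

(iii) The quadratic part is handled by Lemma~\ref{lem:gauss}. For $n\geq4$ write $F_n=\sum K(x_1,\dots,x_n)\chi_{x_1}\cdots\chi_{x_n}$, with $K$ antisymmetric and component indices understood. Then $\|F_n\|$ is the weighted $\ell^1$ norm of $K$ with $x_n$ fixed.

For $i=1,2,3$, let $E_i$ be the operation on kernels that moves the $i$-th field to the site $x_n$. These operations commute and do not increase the norm. The kernel of $\partial^\alpha F_n$ is $\pm n\sum_{x_i}K$, so the norm of $E_iK$ is exactly $[F_n]$. Hence $K$ differs from $(1-E_1)(1-E_2)(1-E_3)K$ by a kernel of norm at most $7[F_n]$, to which we apply (i). In the remaining term three fields are differences. By \eqref{eq:diff} it contributes at most $Cb^2b^{-3}\|F_n\|$.\qed

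\section{Proof of lemma \ref{lem:cum}}\label{app:cum}

We use the tree formula for fermions \cite{lesniewski,GM}. The cumulant of $m$ monomials in $\zeta$ is
\[
\sum_{\text{trees}}\pm\prod_{\text{lines}}\Gamma(x,x')\int dP(t)\,\det\big[t_{ii'}\Gamma(x,x')\big].
\]
The sum is over sets of $m-1$ contractions that join the monomials into a tree. The determinant involves the remaining fields, and $i,i'$ are the monomials they belong to. The probability measure $dP$ does not depend on $\Gamma$ and is supported on Gram matrices of unit vectors. Since $\Gamma(x,x')=\langle\delta_x,\Gamma\delta_{x'}\rangle$, Gram's inequality bounds a determinant of size $n$ by $\|\Gamma\|_{\ell^2\to\ell^2}^n\leq C_b^n$. We carry out the estimates with $2C_b$ in place of $C_b$.

(i) For a single monomial with $n\geq2$ fields $\zeta$, the integral replaces the weight $(\eta/4)^n$ by at most $C_b^{n/2}$. This is the first bound.

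Constant terms do not contribute to higher cumulants. Fix an abstract tree on $m=p+1$ vertices with degrees $d_i$. If the $i$-th monomial has $n_i$ fields $\zeta$, the ends of its lines can be chosen in at most $d_i!\,2^{n_i}$ ways. The factor $2^{n_i}$ and the determinant are absorbed by the weights, since $2\sqrt{2C_b}\leq\eta/4$. The length $\tau$ of the resulting term is at most the sum $\bar\tau$ of the lengths of all monomials and lines. Summing over positions from the leaves to the root gives a factor $C_b$ per line. There are $(m-2)!/\prod(d_i-1)!$ trees with given degrees, so the sum of $\prod d_i!$ over trees is at most $(m-2)!\,C^m$. This gives $\beta_p$.

(ii) Treat $\tilde f$ as one more vertex, and bound its fixed position by the sum over all positions. Every term has $\bar\tau\geq d$. Lowering the decay rate from $2\kappa$ to $\kappa$ gains $e^{-\kappa d}$.

(iii) Write the covariance $\Gamma^\Lambda$ of the quotient as a sum over images on each line of the tree. This unfolds the tree onto the cover. The two cumulants are then sums over the same configurations, and they differ only in having $\Gamma^\Lambda$ or $\Gamma$ in the determinant.

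The terms with $\bar\tau\geq R/4$ gain $e^{-\kappa R/4}$ as in (ii). In the other terms all sites lie in a ball of radius $R/4$. Restricted to this ball, $\Gamma^\Lambda-\Gamma$ has operator norm at most $C_be^{-2\kappa R}$, by Lemma~\ref{lem:gauss}. The determinant with $\Gamma+\sigma(\Gamma^\Lambda-\Gamma)$ is thus bounded by $(2C_b)^n$ for complex $|\sigma|\leq e^{2\kappa R}$. By Schwarz's lemma, its values at $\sigma=0$ and $\sigma=1$ differ by at most $2e^{-2\kappa R}(2C_b)^n$. Summing as in (i) completes the proof.\qed

\end{document}
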